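\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\ri}{\mathrm i}
\newcommand{\rd}{\mathrm d}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Edge and Bulk Universality of Discrete $\beta$-Ensembles\\ for All $\beta>0$}
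\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove universality of the local statistics of off-critical discrete $\beta$-ensembles with one band, for every $\beta>0$. Next to a void, the extreme particles have Tracy--Widom $\beta$ fluctuations. Next to a saturated region, the extreme holes have Tracy--Widom $4/\beta$ fluctuations. In the bulk, the gaps around any prescribed particle converge to a stationary process that depends only on $\beta$ and the local density. The edge theorem of Guionnet and Huang covered voids with $\beta\ge1$. As an application, we obtain the limit law of the longest rows under the Jack--Plancherel measure for all values of the parameter. The proofs combine an optimal local law with the total positivity of the interaction.
\end{abstract}

\tableofcontents

\section{Introduction}

The eigenvalues of large random matrices follow local laws that are insensitive to the details of the model. The same edge laws govern random partitions and random tilings, because the lattice is invisible on the scale of the extreme particles. In the bulk of such discrete models the lattice survives, and the limit is a different object, such as the discrete sine process. This paper treats both regimes at arbitrary inverse temperature.

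Let $\theta=\beta/2>0$, and let $[a,b]$ be an interval with $b-a-N\theta\in\bZ_{>0}$. A \emph{configuration} is a tiling of $[a,b]$ by $N$ rods $[\ell_i-\theta,\ell_i]$, where $\ell_1<\dots<\ell_N$, and by holes of length one. The discrete $\beta$-ensemble of Borodin, Gorin and Guionnet \cite{BGG} with weight $w>0$ on $[a+\theta,b]$ is
\begin{equation}\label{e:model}
\bP(\ell)=\frac1Z\prod_{i<j}W(\ell_j-\ell_i)\prod_iw(\ell_i),\qquad
W(d)=\frac{\Gamma(d+1)\Gamma(d+\theta)}{\Gamma(d)\Gamma(d+1-\theta)}.
\end{equation}

For continuous $\beta$-ensembles the local limits were constructed in \cite{RRV,VV}. Their universality was proved in \cite{BEYbulk,BEY,EY,BFG}, among other works, and the optimal local law in \cite{BMP}.

For \eqref{e:model}, the macroscopic behavior is understood in great generality \cite{BGG,BoGG}. At $\theta=1$ the model is determinantal and its local limits are known \cite{BOO,Jo,BKMM}. The work closest to ours is that of Guionnet and Huang \cite{GH}. They proved rigidity in the presence of a void, away from the saturated regions, and edge universality at a void for $\beta\ge1$. More recently, Huang, Xu and Xu \cite{HXX} obtained edge limits for all $\beta>0$ for certain Markov chains, and hence for the ensembles that are marginals of those chains. Xu \cite{Xu} proved convergence of edge moments of Jack processes for all $\beta>0$, and used \cite{GH} to identify the limit when $\beta\ge1$. Bourgade and Huang \cite{BH} and Riabov \cite{Ri} characterized the Airy$_\beta$ and Sine$_\beta$ processes by their loop equations. This offers another possible route to qualitative edge limits, which we do not use. In the bulk we know of no limit theorem for \eqref{e:model} at general $\theta$, even for special weights.

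Our argument has three parts. First, we turn Nekrasov's equation \cite{BGG} into a summation by parts formula and adapt the moment method of \cite{BMP}. This gives the optimal local law at voids and saturated regions alike. Second, we condition on the particles outside a window, as in \cite{BEYbulk,GH}, and use that the resulting local measure is monotone in its boundary data for every $\beta>0$. At the edge this traps it between two translates of a Gaussian local measure. Monotone comparison is a standard tool for lozenge tilings; see \cite{Ag,AH}. Third, in the bulk the translation needed is about $\sqrt{\log N}$ lattice steps, so trapping alone says nothing about gaps. We show that it suffices nevertheless, because a particle still fluctuates on that scale after the conditioning.

\emph{Conventions.} The constants $C,c>0$ may change from line to line, and $N$ is large. We write $\|X\|_q=(\bE|X|^q)^{1/q}$. We write $X=O_*(t)$ if $\|X\|_q\le C_qt$ for each fixed $q$. An event holds \emph{with overwhelming probability} (w.o.p.) if its probability is at least $1-e^{-N^c}$.

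\subsection{Background on Discrete $\beta$-Ensembles}

Let $U=\bigcup_i[\ell_i-\theta,\ell_i]$. Given a density $\rho$, define its Stieltjes transform, the classical locations and the centered height function by
\[
G(z)=\int\frac{\rho(t)\,\rd t}{z-t},\qquad
\int_{-\infty}^{\gamma_i}\rho=\frac{i-1/2}N,\qquad
h(x)=|U\cap(-\infty,x]|-\theta N\int_{-\infty}^{x/N}\rho .
\]

\begin{definition}\label{d:reg}
A sequence of ensembles \eqref{e:model} is \emph{regular} if there are $\hat a<A<B<\hat b$ and a probability density $0\le\rho\le\theta^{-1}$ on $[\hat a,\hat b]$ with the following properties.
\begin{enumerate}
\item[(i)] Each of $[\hat a,A]$ and $[B,\hat b]$ is \emph{void} ($\rho\equiv0$) or \emph{saturated} ($\rho\equiv\theta^{-1}$). The differences $a-N\hat a$ and $b-N\hat b$ are $O(\log N)$, and are $O(1)$ at a saturated end.
\item[(ii)] On a complex neighborhood $\cM$ of $[A,B]$ there are holomorphic functions $V$ and $v_N=V'+O(1/N)$, real on $\bR$, such that $w(y+1)/w(y)=e^{-v_N(y/N)}$ for real $y\in N\cM$. Put
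\[
u=\theta G-V'/2,\qquad \Sigma(z)=\sqrt{(z-A)(z-B)}.
\]
Then $\cosh u$ and $H=(\sinh u)/\Sigma$ extend holomorphically to $\cM$, and $H$ has no zero there.
\item[(iii)] For every $\ve>0$, w.o.p.\ $\|h\|_\infty\le\ve N$, and outside $N[A-\ve,B+\ve]$ there is no rod on a void side and no hole on a saturated side.
\end{enumerate}
\end{definition}

Proposition \ref{p:GH} shows that Assumptions 1.2, 1.3 and 1.5 of \cite{GH} imply regularity. The further hypothesis on $V_N'$ in their edge theorem, Assumption 1.7, is not needed. Regularity is preserved by reflection, so we discuss only the left edge.

We record what (ii) says about $\rho$. Both $\cosh u$ and $H$ are real on the real axis. Hence, for $A<x<B$,
\[
u(x+\ri0)=-\ri\pi\theta\rho(x),\qquad \sin(\pi\theta\rho(x))=|H(x)\Sigma(x)|>0,
\]
and $\rho$ is analytic there. Inverting $\sinh$ near $A$ gives, in the upper half plane,
\begin{equation}\label{e:sqrt}
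u(z)=f(z)\sqrt{A-z}\quad\text{(void)},\qquad u(z)=-\ri\pi-f(z)\sqrt{A-z}\quad\text{(saturated)},
\end{equation}
with $f$ holomorphic and $f(A)>0$. At a void, $\rho(A+t)=\pi^{-1}s_A\sqrt t\,(1+O(t))$, where $s_A=f(A)/\theta$.

The \emph{dual configuration} $\ell_1^*<\ell_2^*<\cdots$ consists of the right endpoints of the holes, divided by $\theta$. Its density is $\rho^*(t)=\theta(1-\theta\rho(\theta t))$ on $[\hat a/\theta,\hat b/\theta]$. The mass of $\rho^*$ need not be one.

\subsection{Main Results}

In the three theorems below, $\beta>0$ is arbitrary and the ensembles are regular. Let $G_N(z)=\sum_i(Nz-\ell_i)^{-1}$.

\begin{theorem}[Rigidity]\label{t:rig}
Uniformly in $E\in[A,B]$, $\eta\ge1/N$ and $1\le q\le N^c$,
\[
\|G_N(E+\ri\eta)-G(E+\ri\eta)\|_q\le\frac{C\sqrt q}{N\eta}.
\]
Moreover, $\|h\|_\infty\le(\log N)^2$ with probability at least $1-e^{-c(\log N)^2}$, and $\|h\|_\infty\le N^\ve$ w.o.p.\ for each $\ve>0$.
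\end{theorem}

This includes the saturated case left open in \cite[Remark 1.9]{GH}. Next, let $x^G_1<\dots<x^G_N$ be the Gaussian $\beta$-ensemble, with density proportional to $\prod_{i<j}|x_i-x_j|^\beta e^{-\beta N\sum x_i^2/4}$. Let $\gamma_k^G$ be the classical locations of the semicircle law.

\begin{theorem}[Edge universality]\label{t:edge}
Fix $m\ge1$, $\ve>0$ and a bounded Lipschitz function $F:\bR^m\to\bR$. Let $K\le N^{1/4}$ and $\Lambda\subset\{1,\dots,K\}$ with $|\Lambda|=m$. If $[\hat a,A]$ is void, then
\begin{multline*}
\Big|\bE F\Big(\big(N^{2/3}k^{1/3}s_A^{2/3}(\ell_k/N-\gamma_k)\big)_{k\in\Lambda}\Big)
-\bE F\Big(\big(N^{2/3}k^{1/3}(x^G_k-\gamma^G_k)\big)_{k\in\Lambda}\Big)\Big|\\
\le CN^\ve\big(K^4/N\big)^{1/15}.
\end{multline*}
If $[\hat a,A]$ is saturated, the same holds with $(\ell^*,\rho^*,4/\beta)$ in place of $(\ell,\rho,\beta)$.
\end{theorem}

For comparison, \cite[Theorem 1.11]{GH} is the void case with $\beta\ge1$ and $K\le N^{1/13-\ve}$.

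\begin{theorem}[Bulk universality]\label{t:bulk}
For each $\theta>0$ and $0<\varrho<\theta^{-1}$ there is a stationary probability measure $\mathsf S_{\theta,\varrho}$ on $(\theta+\bZ_{\ge0})^{\bZ}$ with the following property. Let $\mathsf S^{(n)}_{\theta,\varrho}$ be its marginal on $n$ consecutive coordinates. For every regular sequence and every fixed $n$, uniformly over $i$ with $\gamma_i$ in a compact subset of $(A,B)$,
\[
d_{\rm TV}\Big({\rm Law}(\ell_{i+1}-\ell_i,\dots,\ell_{i+n}-\ell_{i+n-1}),\ \mathsf S^{(n)}_{\theta,\rho(\gamma_i)}\Big)\le C(\log N)^{-c}.
\]
The marginals $\mathsf S^{(n)}_{\theta,\varrho}$ are continuous in $\varrho$. For such $i$, the variable $\pi\rho(\gamma_i)\sqrt{\beta/\log N}\,(\ell_i-N\gamma_i)$ converges in law to a standard Gaussian.
\end{theorem}

There is no averaging over $i$. The last assertion is the analogue of Gustavsson's theorem for the GUE \cite{Gu}.

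The Jack--Plancherel measure gives a partition $\lambda$ of $n$ the mass
\[
n!\,\theta^n\prod_{\square\in\lambda}\big({\rm arm}(\square)+\theta\,{\rm leg}(\square)+1\big)^{-1}\big({\rm arm}(\square)+\theta\,{\rm leg}(\square)+\theta\big)^{-1}.
\]

\begin{corollary}\label{c:jack}
For every $\theta>0$ and $m\ge1$, the vector $\big(\theta^{-5/6}n^{-1/6}(\lambda_k-2\sqrt{\theta n})\big)_{k\le m}$ converges in law to the $m$ largest points of the Airy$_{2\theta}$ process.
\end{corollary}

We do not treat several bands. We do not claim that the rates in Theorems \ref{t:edge} and \ref{t:bulk} are sharp, and we give no explicit formula for $\mathsf S_{\theta,\varrho}$.

\section{Rigidity of Discrete $\beta$-Ensembles}

From now on distances are measured in lattice units. For $d\ge\theta$ put
\begin{equation}\label{e:omega}
\omega(d)=\log\frac{W(d+1)}{W(d)}=\log\Big(1+\frac\theta d\Big)+\log\Big(1+\frac\theta{d+1-\theta}\Big).
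\end{equation}
This function is positive, decreasing and convex, with $\omega(d)=\beta/d+O(d^{-2})$ and $|\omega'(d)|\asymp d^{-2}$. Stirling's formula gives $\log(W(d)/d^\beta)=O(d^{-2})$. If moving $\ell_i$ one step to the right gives a configuration $\ell+e_i$, then
\begin{equation}\label{e:ratio}
\frac{\bP(\ell+e_i)}{\bP(\ell)}=\frac{w(\ell_i+1)}{w(\ell_i)}\prod_{j\ne i}\frac{(\ell_i-\ell_j+\theta)(\ell_i-\ell_j+1)}{(\ell_i-\ell_j)(\ell_i-\ell_j+1-\theta)}.
\end{equation}
We write $\nabla_iF=F(\ell+e_i)-F(\ell)$.

\subsection{Summation by Parts}

Fix a small $\delta>0$. The closed $4\delta$-neighborhood of $[A,B]$ should lie in $\cM$ and avoid $\hat a,\hat b$. Let $\Gamma'$ be the boundary of the $3\delta$-neighborhood. Let $\Gamma$ be an ellipse around $[A,B]$ within the $\delta$-neighborhood. Let $I$ be a closed interval inside $\Gamma$ whose interior contains $[A,B]$. Finally, let $\Omega$ be the event in Definition \ref{d:reg}(iii), with $\ve$ small in terms of these choices.

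Define
\[
\cG(\xi)=\int_U\frac{\rd y}{\xi-y},\qquad \Delta(\xi)=\cG(\xi)-\theta G(\xi/N)=\int\frac{h'(y)\,\rd y}{\xi-y},
\]
and
\begin{align*}
P^+(\xi)&=e^{\cG(\xi)}=\prod_i\Big(1+\frac\theta{\xi-\ell_i}\Big)=1+\sum_i\frac{p_i^+}{\xi-\ell_i},\\
P^-(\xi)&=e^{-\cG(\xi+1-\theta)}=\prod_i\Big(1-\frac\theta{\xi+1-\ell_i}\Big)=1-\sum_i\frac{p_i^-}{\xi+1-\ell_i}.
\end{align*}
Here $p_i^\pm=\theta\prod_{j\ne i}(1\pm\theta/(\ell_i-\ell_j))$. As for Kerov's transition measures \cite{Ke}, these residues are nonnegative, and $\sum_ip_i^\pm=N\theta$. The number $p_i^\pm$ vanishes exactly when a neighboring rod blocks the move $\ell_i\mapsto\ell_i\pm1$. Set
\[
c_i^+=e^{-v_N(\ell_i/N)/2}p_i^+1_{\ell_i\in NI},\qquad c_i^-=e^{v_N((\ell_i-1)/N)/2}p_i^-1_{\ell_i-1\in NI},
\]
and $S_i[f]=c_i^+f(\ell_i)-c_i^-f(\ell_i-1)$. By \eqref{e:ratio}, $\bP(\ell)c_i^+(\ell)=\bP(\ell+e_i)c_i^-(\ell+e_i)$. Therefore, for any function $F$ of the configuration,
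\begin{equation}\label{e:ibp}
\bE\big[F\,S_i[f]\big]=-\bE\big[c_i^+f(\ell_i)\nabla_iF\big].
\end{equation}
This also holds conditionally on any particles other than $\ell_i$. The case $F=1$ is the cancellation of residues behind Nekrasov's equation.

Put
\[
\Phi^\pm(\xi)=e^{\mp v_N(\xi/N)/2}P^\pm(\xi),\quad \chi=\Phi^++\Phi^-,\quad J(\xi)=\sum_iS_i\Big[\frac1{\xi-\cdot}\Big],\quad\cR=\chi-J.
\]
Thus $J$ is the sum of the polar parts of $\chi$ in $NI$. With $d=\xi-\ell_i$, a direct computation gives
\begin{equation}\label{e:gradchi}
\nabla_i\chi=\frac{\theta\Phi^+}{(d-1)(d+\theta)}-\frac{\theta\Phi^-}{d(d+1-\theta)}.
\end{equation}
Below, $\nabla_i$ is only used when $c_i^+>0$. On $\Omega$, and one move away from it, $\cR(Nz)$ is holomorphic on and inside $\Gamma'$. So it is the Cauchy integral of $\chi(N\cdot)$ over $\Gamma'$. On $\Omega$ the functions $P^\pm(N\cdot)$ are bounded above and below near $\Gamma\cup\Gamma'$, because the factors coming from a saturated region telescope. Hence
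\begin{equation}\label{e:gradR}
\nabla_i\cR(Nz)=O(N^{-2})\quad\text{on $\Omega$, if }\operatorname{dist}(z,[A,B])\le2\delta.
\end{equation}

\begin{lemma}\label{l:moment}
Suppose $\Im\xi\ge1$ or $\xi\in N\Gamma$. Let $q\le N^c$ be a positive integer, let $\sqrt q\le\eta\le N$, and let $s\ge\eta/N$ be a random variable. Assume that on $\Omega$,
\[
\max_i|\nabla_iJ(\xi)|\le\frac{Cs}{\eta^2},\qquad\sum_i\frac{c_i^+|\nabla_iJ(\xi)|}{|\xi-\ell_i|}\le\frac{Cs^2}{\eta^2}.
\]
Then $\|J(\xi)\|_{2q}\le C\sqrt q\,\|s\|_{2q}/\eta$.
\end{lemma}

\begin{proof}
Use \eqref{e:ibp} with $F=|J|^{2q-2}\bar J$. Since $|J|\le CN$ always, $\Omega^c$ contributes at most $N^{-2q}$. Thus
\[
\bE|J|^{2q}\le Cq\,\bE\big[(|J|+Cs/\eta^2)^{2q-2}s^2/\eta^2\big]+N^{-2q}.
\]
By H\"older's inequality, $X=\eta\|J\|_{2q}/\|s\|_{2q}$ satisfies $X^{2q}\le Cq(X+C/\eta)^{2q-2}+1$. If $X\ge\sqrt q$, this gives $X^2\le Cq(1+C/q)^{2q}+1\le Cq$.
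\end{proof}

\subsection{Proof of Theorem \ref{t:rig}}

In this proof $\|\cdot\|$ means $\|\cdot\|_{2q}$.

\emph{Step 1: the macroscopic scale.} By \eqref{e:gradchi} and \eqref{e:gradR}, Lemma \ref{l:moment} applies on $N\Gamma$ with $s=1$ and $\eta=N$. So $\|J\|\le C\sqrt q/N$ there.

Work on $\Omega$, and let $\Delta_0(z)=\int_{NI}h'(y)(Nz-y)^{-1}\rd y$. By (i) and (iii), $\int_{\bR\setminus NI}|h'|=O(1)$. Consequently $\Sigma\Delta_0$ is holomorphic off $I$ and equals $O(1/N)$ at infinity. On $\Gamma\cup\Gamma'$ we have $|\Delta_0|\le C\ve$ and
\begin{equation}\label{e:macro}
\chi(Nz)=2\cosh u+2H\Sigma\Delta_0+O(|\Delta_0|^2+1/N).
\end{equation}
Write $\chi=\cR+J$ and divide by $2H$. Then apply the exterior Cauchy projection, which is bounded on $L^2(\Gamma)$ and annihilates $(\cR(N\cdot)-2\cosh u)/H$. For small $\ve$ the quadratic term is absorbed, and
\[
\|\Delta_0\|_{L^2(\Gamma)}\le C\|J(N\cdot)\|_{L^2(\Gamma)}+C/N.
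\]
Cauchy's formula gives the same bound for $|\Delta_0|$ at distance at least $2\delta$ from $[A,B]$. Insert this in \eqref{e:macro} on $\Gamma'$, and recall that $\Delta(\xi)$ decays like $\xi^{-2}$. The event $\Omega^c$ is again negligible. For $\xi=x+\ri\eta$ with $x\in N[A,B]$ we obtain
\begin{align}
\|\cR(\xi)-2\cosh u(\xi/N)\|&\le C\sqrt q/N,&&1\le\eta\le2\delta N,\label{e:Rest}\\
\|\Delta(\xi)\|&\le C\sqrt q\,N/\eta^2,&&\eta\ge2\delta N.\label{e:far}
\end{align}

\emph{Step 2: a self-consistent equation.} Let $x\in N[A,B]$ and $C_0\sqrt q\le\eta\le2\delta N$, with $C_0$ large. Write $u=u(\xi/N)$ and
\[
g=u+\Delta=\cG-V'/2,\qquad s=|\sinh g|+\eta/N+1/\eta,\qquad s_0=|\Sigma(\xi/N)|\ge c\sqrt{\eta/N}.
\]
We have $|e^{\pm g}|\le1+2|\sinh g|$ and $|e^{\pm g}\sin\Im g|\le2|\sinh g|$. Since $\Im V'=O(\eta/N)$, it follows that $|e^{\pm g}\sin\Im\cG|\le Cs$. Since $\int_\bR(\xi-y)^{-2}\rd y=0$, for bounded real $t$ we also have
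\[
|\cG'(\xi+t)|\le C\min\Big\{\int_U\frac{\rd y}{|\xi-y|^2},\int_{\bR\setminus U}\frac{\rd y}{|\xi-y|^2}\Big\}\le\frac{C|\sin\Im\cG(\xi)|}\eta .
\]
This bound is symmetric in rods and holes, which is why saturation causes no difficulty. These estimates give
\[
\Phi^\pm=e^{\pm g}+O(s/\eta),\qquad\sum_i\frac{c_i^+}{|\xi-\ell_i|^2}\le\frac{C|\Im P^+|}\eta\le\frac{Cs}\eta .
\]
By \eqref{e:gradchi}, $|\nabla_i\chi|\le Cs|\xi-\ell_i|^{-2}$. With \eqref{e:gradR} and $s\ge\eta/N$, we get $|\nabla_iJ|\le Cs/(\eta|\xi-\ell_i|)$ on $\Omega$. So Lemma \ref{l:moment} applies.

Put $Q=|\cosh g-\cosh u|$ and $\tau=\sqrt q/\eta$. The lemma and \eqref{e:Rest} give $\|Q\|\le C\tau\|s\|$. From $|\sinh^2g-\sinh^2u|\le Q(Q+C)$ we get $s\le C(s_0+\tau+Q+Q^{1/2})$. As $\tau\le1/C_0$ is small, we conclude that
\begin{equation}\label{e:Q}
\|Q\|\le C\tau(s_0+\tau).
\end{equation}

\emph{Step 3: stability.} By \eqref{e:sqrt} and its analogue at $B$, we have $\Im u\in[-\pi+cs_0,-cs_0]$. For every configuration, $\Im g\in[-\pi-C\eta/N,C\eta/N]$. For small $\delta$, the point $\zeta=(g+u)/2$ therefore satisfies $|\sinh\zeta|\ge cs_0\ge c|\sinh u|$. Since $|\Im\Delta|\le\pi$,
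\[
c|\Delta|\le|\sinh(\Delta/2)|=|\sinh(\zeta-u)|\le C|\sinh\zeta|.
\]
Now $Q=2|\sinh\zeta\,\sinh(\Delta/2)|$, so $|\Delta|\le C\min\{Q/s_0,Q^{1/2}\}$. Use the first bound if $\tau\le s_0$, and the second otherwise. Then \eqref{e:Q} yields
\begin{equation}\label{e:locallaw}
\|\Delta(x+\ri\eta)\|\le C\sqrt q/\eta .
\end{equation}
Because $|h'|\le1$, we have $|\Delta'|\le\pi/\eta$. This extends \eqref{e:locallaw} to $0<\eta\le C_0\sqrt q$. Large $\eta$ are covered by \eqref{e:far}. As $\cG(\xi)-\theta G_N(\xi/N)=O(1/\eta)$ for $\eta\ge1$, the first claim follows.

\emph{Step 4: the height function.} The Poisson extension of $h=h_0$ is
\begin{equation}\label{e:poisson}
h_\eta(x)=\frac1\pi\int\frac{\eta\,h(y)\,\rd y}{(x-y)^2+\eta^2}=\frac1\pi\int_\eta^\infty\Re\Delta(x+\ri t)\,\rd t.
\end{equation}
Use \eqref{e:far} and \eqref{e:locallaw} for $t\ge1$, and the bound on $\Delta'$ for $t\le1$. This gives $\|h(x)\|\le C\sqrt q\log N$ on $N[A,B]$. Hence $\bP(|h(x)|\ge t\log N)\le Ce^{-ct^2}$ for $t\le N^c$. The function $h$ is $1$-Lipschitz and compactly supported. On each side of $N[A,B]$ it is monotone up to $O(1)$. A union bound finishes the proof. \qed

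\subsection{Duality and Extreme Particles}

The next lemma is a form of the transposition symmetry $\theta\leftrightarrow1/\theta$ of Jack polynomials. For $\theta=1$ see \cite{BKMM}.

\begin{lemma}\label{l:dual}
The dual configuration has a law of the form \eqref{e:model} on $[a/\theta,b/\theta]$, with parameter $\theta^*=1/\theta$ and a weight satisfying
\begin{equation}\label{e:dualw}
\frac{w^*(x+1)}{w^*(x)}=\frac{w(y)}{w(y+1)}\,\frac{(b-y)(b-y-1+\theta)}{(y-a)(y+1-\theta-a)},\qquad y=\theta x+\theta-1.
\end{equation}
\end{lemma}

\begin{proof}
Moving a particle from $y$ to $y+1$ moves a dual particle from $x+1$ to $x$. Let $k(t)=(y-t)^{-1}+(y+1-\theta-t)^{-1}$. The product in \eqref{e:ratio} is the exponential of the integral of $k$ over the other rods. The corresponding product for the dual move $x\mapsto x+1$ is the exponential of the integral of the same $k$ over the other holes. These two sets partition $[a,b]\setminus[y-\theta,y+1]$. The exponential of the integral of $k$ over this set is the inverse of the last fraction in \eqref{e:dualw}. So the two laws have the same ratios under single moves, and single moves connect the state space.
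\end{proof}

The dual objects satisfy
\begin{equation}\label{e:dualG}
h^*(x)=-h(\theta x)/\theta+O(\log N),\qquad\theta^*G^*(z/\theta)=\log\frac{z-\hat a}{z-\hat b}-\theta G(z).
\end{equation}
The following lemma does not assume regularity.

\begin{lemma}\label{l:out}
Consider an ensemble of the form \eqref{e:model} in $[-CN,CN]$, with any number of particles. Let $\rho$ be a bounded density with compact support in $[A,\infty)$. Let $m\ge1$, $T\le CN$ and $\kappa\le1$, and suppose $0<\tau:=m\log N/T\le c\kappa$. Assume that
\[
\frac{w(y+1)}{w(y)}e^{\beta G(y/N)}\ge e^\kappa\quad\text{for all sites }y\in[y_0,NA-T/2].
\]
Then $\bP(y_0\le\ell_1\le NA-T,\ \|h\|_\infty\le m)\le CNe^{-c\kappa/\tau}$.
\end{lemma}

\begin{proof}
On this event at most $Cm$ particles lie to the left of $NA$. By averaging, some $y_*\in[NA-T,NA-T/2]$ satisfies
\[
\sum_{\ell_j\le NA}(1+|\ell_j-y_*|)^{-1}\le C_1\tau .
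\]
Translate the $k\ge1$ particles to the left of $y_*$ by $\lfloor1/(2C_1\tau)\rfloor$ steps to the right. They stay to the left of $y_*$, and their mutual interaction is unchanged. Each step $y\mapsto y+1$ changes the logarithm of the remaining factors by
\[
\log\frac{w(y+1)}{w(y)}-\sum_{j>k}\omega(\ell_j-y-1).
\]
The terms with $\ell_j\le NA$ sum to $O(\tau)$. By integration by parts, the others sum to $-\beta G(y/N)+O(m/T)$. So each step gains at least $\kappa/2$. The configuration is determined by its image and $k$, and the bound follows.
\end{proof}

\section{Local Measures}

\subsection{Monotonicity}

For nonnegative functions on $\bR^n$, or on a product of shifted copies of $\bZ$, write $p\preceq\tilde p$ if
\[
p(x)\tilde p(y)\le p(x\wedge y)\,\tilde p(x\vee y)\quad\text{for all }x,y.
\]
We use two classical facts about probability densities with $p\preceq\tilde p$; see \cite{Ho,AD,KR}. First, their marginals on any set of coordinates satisfy the same relation. Second, they can be coupled so that $x\le\tilde x$ coordinatewise.

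\begin{lemma}\label{l:mono}
Let $p(x)=\prod_{j<k}f_{jk}(x_k-x_j)\prod_kw_k(x_k)$ with log-concave $f_{jk}$. Let $\tilde p$ have the same $f_{jk}$ and weights $\tilde w_k$. If $w_k\preceq\tilde w_k$ for all $k$, then $p\preceq\tilde p$.
\end{lemma}

\begin{proof}
Replacing $(x,y)$ by $(x\wedge y,x\vee y)$ replaces $x_k-x_j$ and $y_k-y_j$ by two numbers between them with the same sum. By log-concavity, the product of the two values of $f_{jk}$ does not decrease.
\end{proof}

For every $\beta>0$ this applies to the continuous interaction $d^\beta1_{d>0}$. It also applies to the discrete interaction, because $\omega$ is decreasing.

The next lemma is the key to the bulk. For a law $p$ on nondecreasing integer vectors $\lambda=(\lambda_0,\dots,\lambda_n)$, let $p_t(\lambda)=p(\lambda-t\one)$, where $\one=(1,\dots,1)$.

\begin{lemma}\label{l:pattern}
Let $1\le M\le K$ be integers. Let $p,\tilde p$ be two such laws, both positive on all nondecreasing vectors with entries in $[-5K,5K]$. Assume that
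\begin{enumerate}
\item[(a)] $p_{-1}\preceq p$ and $p_{-K}\preceq\tilde p\preceq p_K$;
\item[(b)] $p(\lambda_0\ge4K)\ge e^{-\kappa K}$ and $p(\lambda_n\le-4K)\ge e^{-\kappa K}$;
\item[(c)] both laws give mass at least $1-\ve$ to $\{|\lambda_0|\le K,\ \lambda_n-\lambda_0\le M\}$.
\end{enumerate}
Then the two laws of $\lambda-\lambda_0\one$ are within $C(M\kappa+\ve)$ in total variation.
\end{lemma}

\begin{proof}
By (a), $D(\lambda)=\log(p(\lambda+\one)/p(\lambda))$ is nonincreasing in $\lambda$. In particular, $p(\lambda+\one)\le e^{D(3K\one)}p(\lambda)$ whenever $\lambda_0\ge3K$. Iterating $K$ times gives $p(\lambda_0\ge4K)\le e^{KD(3K\one)}$. In the same way, $p(\lambda_n\le-4K)\le e^{-KD(-3K\one)}$. So (b) implies $|D(t\one)|\le\kappa$ for $|t|\le3K$.

For a pattern $0=\alpha_0\le\dots\le\alpha_n\le M$, put $f_\alpha(t)=\log(p(t\one+\alpha)/p(t\one))$, and define $\tilde f_\alpha$ likewise. Then
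\[
0\le f_\alpha(t)-f_\alpha(t+1)=D(t\one)-D(t\one+\alpha)\le D(t\one)-D((t+M)\one).
\]
The right side telescopes, so $f_\alpha$ varies by at most $2M\kappa$ on $[-2K,2K]$. By (a), $f_\alpha(t+K)\le\tilde f_\alpha(t)\le f_\alpha(t-K)$. Hence, for $|t|\le K$,
\[
p(t\one+\alpha)=p(t\one)e^{f_\alpha(0)+O(M\kappa)},\qquad\tilde p(t\one+\alpha)=\tilde p(t\one)e^{f_\alpha(0)+O(M\kappa)}.
\]
Sum over $t$. Conditionally on the event in (c), both pattern laws are proportional to $e^{f_\alpha(0)+O(M\kappa)}$.
\end{proof}

\subsection{Conditional Fluctuations}

Hypothesis (b) will come from a conditional central limit theorem. We derive it from \eqref{e:ibp} by Stein's method, which was applied to continuous $\beta$-ensembles in \cite{LLW}. Let $\mathcal N$ be a standard Gaussian variable.

\begin{proposition}\label{p:clt}
Let $x/N$ lie in a compact subset of $(A,B)$. Let $T_0=\log N$ and $N^{1/30}\le T\le\delta N$, and put
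\[
\sigma^2=\frac\theta{2\pi^2}\log\frac T{T_0},\qquad Y=\frac{h_{T_0}(x)-h_T(x)}\sigma,\qquad Z=\frac{h_T(x)}\sigma.
\]
Let $\mathcal J$ be a deterministic set of indices, possibly empty, such that w.o.p.\ $|\ell_j-x|\ge T^2$ for all $j\in\mathcal J$. Let $\cF$ be generated by these $\ell_j$. If $\psi_1,\psi_2$ are $1$-Lipschitz and $|\psi_2|\le1$, then
\[
\bE\Big|\bE\big[(\psi_1(Y)-\bE\psi_1(\mathcal N))\,\psi_2(Z)\,\big|\,\cF\big]\Big|\le C/\sigma.
\]
\end{proposition}

\begin{proof}
Let $\varphi=\pi\theta\rho(x/N)$ and $\xi=x+\ri\eta$, with $T_0\le\eta\le\delta N$. Then $u=-\ri\varphi+O(\eta/N)$. By \eqref{e:Q}, \eqref{e:locallaw} and Cauchy's formula,
\[
e^{\pm g}=O_*(1),\qquad\Delta=O_*(1/\eta),\qquad\cG'=O_*(\eta^{-2}+N^{-1}).
\]
Expanding $\chi$ and using \eqref{e:Rest} gives $J(\xi)=-2\ri\sin\varphi\,\Delta(\xi)+O_*(\eta^{-2}+N^{-1})$. Define
\[
k_\eta(y)=\frac\eta{(y-x)^2+\eta^2},\qquad f(y)=\int_{T_0}^Tk_\eta(y)\,\rd\eta=\frac12\log\frac{(y-x)^2+T^2}{(y-x)^2+T_0^2}.
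\]
By \eqref{e:poisson},
\begin{equation}\label{e:SY}
\sum_iS_i[f]=-\int_{T_0}^T\Im J(x+\ri\eta)\,\rd\eta=2\pi\sigma\sin\varphi\;Y+O_*(1).
\end{equation}

Next we estimate sums weighted by $c_i^\pm$. The bound $\Im P^\pm(\xi)=O_*(1)$ and the identity $\sum p_i^\pm=N\theta$ give
\begin{equation}\label{e:mass}
\sum_{|\ell_i-x|\le r}c_i^\pm=O_*(r),\qquad r\ge T_0.
\end{equation}
More precisely, $\sum_ip_i^+k_\eta(\ell_i)=-\Im P^+(\xi)=e^{V'(x/N)/2}\sin\varphi+O_*(1/\eta+\eta/N)$. Also $c_i^+=p_i^+(e^{-V'(x/N)/2}+O(|\xi-\ell_i|/N))$. Bounding the last error by Cauchy--Schwarz, we get
\[
\sum_ic_i^+k_\eta(\ell_i)=\sin\varphi+O_*\big(1/\eta+\sqrt{\eta/N}\big).
\]
We have $0\le\log(T/T_0)-f(y)\le\frac12\log(1+(y-x)^2/T_0^2)$ and $f(y)\le T^2/(y-x)^2$. Dyadic summation with \eqref{e:mass} now shows that
\begin{equation}\label{e:sums}
\begin{gathered}
\sum_ic_i^+f(\ell_i)k_{T_0}(\ell_i)=\sin\varphi\,\log\frac T{T_0}+O_*(1),\qquad\sum_ic_i^+f(\ell_i)=O_*(T),\\
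\sum_{i\in\mathcal J}\big(c_i^+f(\ell_i)+c_i^-f(\ell_i-1)\big)=O_*(1).
\end{gathered}
\end{equation}

Stein's equation $\phi'(t)-t\phi(t)=\psi_1(t)-\bE\psi_1(\mathcal N)$ has a solution with $|\phi|,|\phi'|,|\phi''|\le2$ \cite[Lemma 2.4]{CGS}. Take $F=\phi(Y)\psi_2(Z)$. A move of $\ell_i$ lowers $h$ by a nonnegative function of integral $\theta$ supported in $[\ell_i-\theta,\ell_i+1]$. Thus $\nabla_ih_\eta(x)=-\frac\theta\pi k_\eta(\ell_i)(1+O(1/\eta))$, and
\[
\nabla_iF=-\frac\theta{\pi\sigma}\phi'(Y)\psi_2(Z)k_{T_0}(\ell_i)+O\Big(\frac{k_{T_0}(\ell_i)}{T_0}+\frac1T\Big).
\]
Sum the conditional form of \eqref{e:ibp} over $i\notin\mathcal J$. By \eqref{e:SY} and \eqref{e:sums},
\[
2\pi\sigma\sin\varphi\;\bE\big[(Y\phi(Y)-\phi'(Y))\psi_2(Z)\,\big|\,\cF\big]=O_*(1).\qedhere
\]
\end{proof}

As in Step 4 above,
\begin{equation}\label{e:short}
h(x)-h_{T_0}(x)=O_*(\log\log N),\qquad h_{\delta N}(x)=O_*(1).
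\end{equation}
Take $\mathcal J=\emptyset$, $\psi_2=1$ and $T=\delta N$. Then $h(x)/\sigma$ is within Wasserstein distance $C\log\log N/\sqrt{\log N}$ of $\mathcal N$. Moreover,
\begin{equation}\label{e:hl}
\ell_i\le x\iff h(x)\ge\theta\Big(i-N\int_{-\infty}^{x/N}\rho\Big).
\end{equation}
For $x=N\gamma_i+t$ with $|t|\le\sqrt N$, the threshold equals $-\theta\rho(\gamma_i)t+O(1)$. This proves the last assertion of Theorem \ref{t:bulk}.

\section{Edge Universality}

We prove Theorem \ref{t:edge} for any ensemble in $[-CN,CN]$ with the following two properties. Here $\rho$ is bounded, of any mass, and compactly supported in $[A,\infty)$.
\begin{enumerate}
\item[(E1)] Near $A$ we have $\log(w(y+1)/w(y))=-V'(y/N)+O(\log N/N)$ with $V$ analytic, and $u=\theta G-V'/2$ has the void form in \eqref{e:sqrt}.
\item[(E2)] For each $\ve>0$, w.o.p.\ $\|h\|_\infty\le N^\ve$ and $\ell_1\ge N(A-\ve)$.
\end{enumerate}
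At a void these follow from regularity and Theorem \ref{t:rig}. At a saturated edge they hold for the dual ensemble. Indeed, \eqref{e:dualw} and \eqref{e:dualG} give
\[
(V^*)'(z/\theta)=-V'(z)+2\log\frac{z-\hat a}{\hat b-z},\qquad u^*(z/\theta)=-\ri\pi-u(z).
\]

Fix a small $\ve>0$ and put $r_k=(N/k)^{1/3}$. Apply Lemma \ref{l:out} with $m=N^\ve$, $T=N^{1/3+2\ve}$, $\kappa=c\sqrt{T/N}$ and $y_0=N(A-c)$. It shows that $\ell_1\ge NA-T$ w.o.p. Since $\ve$ is arbitrary, we conclude that w.o.p.
\begin{equation}\label{e:rigid}
\sup_y\Big|\#\{j:\ell_j\le y\}-N\int_{-\infty}^{y/N}\rho\Big|\le N^\ve,\qquad|\ell_k-N\gamma_k|\le N^\ve r_k\quad(k\le cN).
\end{equation}
Let $\tilde\ell_k=N(A+s_A^{-2/3}(x_k^G+2))$. This is a continuous ensemble with a quadratic potential $\tilde V$. Its limiting density satisfies $|\rho(t)-\tilde\rho(t)|\le C(t-A)^{3/2}$ for $t\ge A$. For every $\beta>0$, \cite[Theorem 2.4]{BEY} states that w.o.p.\ $|x_k^G-\gamma_k^G|\le N^{-2/3+\ve}\min(k,N+1-k)^{-1/3}$ for all $k$. So \eqref{e:rigid} also holds for $\tilde\ell$ and $\tilde\rho$.

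Set
\[
L=\lceil(KN)^{1/5}\rceil,\qquad D=N(\gamma_L-A)\asymp Lr_L,\qquad s=N^{2\ve}r_L.
\]
Then $K\le L\le2N^{1/4}$ and $D^2\le CN$. Also $N|\gamma_j-\tilde\gamma_j|\le C$ for $j\le2L$. In each model, fix the particles with index larger than $L$ so that \eqref{e:rigid} holds w.o.p.\ conditionally on them. By Markov's inequality, such data have overwhelming probability.

Let $\nu^{\rm dis}$ be the conditional law of $(\ell_1,\dots,\ell_L)$. Write $x_j=\ell_j$ for $j>L$. Let $\nu$ be the law on $NA-D\le x_1<\dots<x_L<x_{L+1}$ with density proportional to $e^\cH$, where
\[
\cH(x)=\beta\sum_{k\le L,\ j>k}\log(x_j-x_k)-N\sum_{k\le L}V(x_k/N).
\]
Define $\tilde\nu$ in the same way from the Gaussian data. It is within $e^{-N^c}$ of the conditional law of $(\tilde\ell_k)_{k\le L}$ in total variation. Let $\tilde\nu_t$ be its translate by $t$.

\begin{proposition}\label{p:sand}
We have $\tilde\nu_{-s}\preceq\nu\preceq\tilde\nu_s$.
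\end{proposition}

\begin{proof}
We prove the second relation; the first is symmetric. The one-body weights of $\nu$ and $\tilde\nu_s$ are supported on intervals whose endpoints are correctly ordered. By Lemma \ref{l:mono}, it suffices to compare their logarithmic derivatives at a point $x$ of both intervals. For $\nu$ this derivative is
\[
\Xi(x)-\sum_{L<j\le2L}\frac\beta{\ell_j-x},\qquad\Xi(x)=-V'(x/N)-\sum_{j>2L}\frac\beta{\ell_j-x}.
\]
Let $z=x/N$. By \eqref{e:rigid} and the identity $V'(A)=\beta G(A)$,
\[
\Xi(x)=\beta\int_A^{\gamma_{2L}}\frac{\rho(t)\,\rd t}{t-A}-\beta(z-A)\int_{\gamma_{2L}}^\infty\frac{\rho(t)\,\rd t}{(t-A)(t-z)}+O\Big(\frac{N^\ve}D+\frac DN\Big).
\]
The same formula holds for $\tilde\Xi$ with $\tilde\rho$. The bound on $\rho-\tilde\rho$ and $D^2\le CN$ give $|\Xi(x)-\tilde\Xi(x)|\le CN^\ve/D$. Moreover $\tilde\Xi(x-s)\ge\tilde\Xi(x)-Cs/N$. Finally, $\tilde\ell_j+s-\ell_j\ge s/2$ for $L<j\le2L$, so
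\[
\sum_{L<j\le2L}\Big(\frac1{\ell_j-x}-\frac1{\tilde\ell_j+s-x}\Big)\ge\frac{cLs}{D^2}\ge\frac{cN^{2\ve}}D.
\]
This gain exceeds the errors.
\end{proof}

\begin{proposition}\label{p:TV}
Spread each atom $\ell$ of $\nu^{\rm dis}$ uniformly over $\ell+[0,1)^L$. The resulting law is within $N^{C\ve}L^{4/3}N^{-1/3}$ of $\nu$ in total variation.
\end{proposition}

\begin{proof}
Let $\cA_t$ be the set of $x_1<\dots<x_L<x_{L+1}$ with $|x_k-N\gamma_k|\le tN^{3\ve}r_k$ for all $k\le L$. The set $\cA_1$ has overwhelming probability under $\nu^{\rm dis}$, and also under $\nu$ by Proposition \ref{p:sand}. By (E1), on the configurations in $\cA_2$,
\begin{equation}\label{e:disw}
\log\nu^{\rm dis}(x)={\rm const}+\cH(x)+\sum_{k\le L,\ j>k}\log\frac{W(x_j-x_k)}{(x_j-x_k)^\beta}+O\Big(\frac{LD\log N}N\Big).
\end{equation}

\emph{Forces.} On $\cA_2$ the counting function is within $N^{C\ve}$ of its classical value. So at most $N^{C\ve}$ particles lie within $r_k$ of $x_k$. The sum of $1/(x_k-x_j)$ over all the others is $\Re G(x_k/N+\ri0)+O(N^{C\ve}/r_k)$. This follows by integration by parts and the $\frac12$-H\"older continuity of $\rho$ near $A$. By (E1), $\beta\Re G-V'=O(N^{C\ve-1/3})$ at $x_k/N$. Hence
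\begin{equation}\label{e:force}
\partial_k\cH=\sum_{0<|x_j-x_k|\le r_k}\frac\beta{x_k-x_j}+O(N^{C\ve}/r_k).
\end{equation}

\emph{Small gaps.} We claim that under either law, for $k\le L$ and $y\ge0$,
\begin{equation}\label{e:wegner}
{\rm Prob}\big(\cA_1,\ x_{k+1}-x_k\in[y,y+1)\big)\le N^{C\ve}/r_k.
\end{equation}
Let $m_0=\lceil N^{4\ve}\rceil$. If $k\le2m_0$, take $i=1$. Otherwise, on $\cA_1$ some $i\in(k-m_0,k]$ has $x_i-x_{i-1}\ge cr_k$. Split the event according to $i$. Move the block $x_i,\dots,x_k$ to the left by $t\le t_0=N^{-C_1\ve}r_k$, with $C_1$ large.

We apply \eqref{e:force} along this motion. Pairs within the block cancel up to $O(N^{C\ve}/r_k)$. Particles to the right of the block increase $\cH$. Particles to its left stay at distance at least $cr_k$. So $\cH$ decreases by at most $1$. The correction sum in \eqref{e:disw} changes only through pairs with one particle in the block. Its change is at most $C\sum_{p\in[i,k],\,j\notin[i,k]}(j-p)^{-2}\le C\log m_0$. Thus either density loses at most a factor $N^{C\ve}$. The images for different integers $t\le t_0$ are disjoint, which proves \eqref{e:wegner}.

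\emph{Comparison.} Let $f_1$ be the spread discrete weight, normalized by dropping the constant in \eqref{e:disw}. Let $f_2=e^\cH$ on the support of $\nu$. With $C$ large, put
\[
\mathcal E(x)=N^{C\ve}\sum_{k\le L}\Big(\frac1{x_{k+1}-x_k}+\frac1{r_k}\Big).
\]
If $x\in\cA_1$ and $\mathcal E(x)\le1$, then all these gaps are large. In that case \eqref{e:disw} and \eqref{e:force} give $|\log(f_1/f_2)|\le\mathcal E(x)$ on the unit cube containing $x$. By \eqref{e:wegner}, the mean of $\min\{1,|\log(f_1/f_2)|\}$ under either normalized density is at most
\[
\ve_1=N^{C\ve}\sum_{k\le L}r_k^{-1}\le N^{C\ve}L^{4/3}N^{-1/3}.
\]
Therefore $\int\min(f_1,f_2)\ge(1-\ve_1)\max\{\int f_1,\int f_2\}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:edge}]
By Proposition \ref{p:sand}, we can couple $x\sim\nu$ and $\tilde x\sim\tilde\nu$ so that $x\le\tilde x+s\one$. The same proposition gives $\bE x_k\ge\bE\tilde x_k-s$. Hence $\bE|x_k-\tilde x_k|\le3s$. The test function varies on the scale $r_k\ge r_K$ in the variable $x_k$. By Proposition \ref{p:TV}, the two conditional expectations differ by at most
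\[
N^{C\ve}\big((K/L)^{1/3}+L^{4/3}N^{-1/3}\big)\le CN^{C\ve}(K^4/N)^{1/15}.
\]
Average over the boundary data and rename $\ve$.
\end{proof}

\section{Bulk Universality}

There is no known reference model in the bulk. We therefore compare two arbitrary ensembles of different sizes.

\begin{proposition}\label{p:bulk}
Fix $n$ and two regular sequences with the same $\theta$. Take sizes $N\le\tilde N\le N^2$. Take indices $i,\tilde\imath$ whose classical locations lie in fixed compact subsets of the open bands and satisfy $|\rho(\gamma_i)-\tilde\rho(\tilde\gamma_{\tilde\imath})|\le N^{-1/2}$. Then the laws of the $n$ gaps following $\ell_i$ and $\tilde\ell_{\tilde\imath}$ are within $C(\log N)^{-c}$ in total variation.
\end{proposition}

\begin{proof}
Call an event \emph{likely} if its probability is at least $1-C(\log N)^{-c}$. With $\ve>0$ to be fixed in Step 4, put
\[
K=\lceil(\ve\log N\log\log N)^{1/2}\rceil,\quad L_0=\lceil N^{1/10}\rceil,\quad L_1=L_0\lceil\log N\rceil^3,\quad R=\lfloor N^{1/2}\rfloor.
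\]
Let $\varrho=\rho(\gamma_i)$, and let $x_0$ be the point of $a+i\theta+\bZ$ nearest to $N\gamma_i$. Define
\[
y_k=\ell_{i+k}-x_0,\qquad\lambda_k=y_k-k\theta\in\bZ,\qquad\zeta_k=|y_k-k/\varrho|.
\]
Make the same definitions in the second ensemble, with the same $\varrho$. In both, the classical value of $y_k$ is $k/\varrho+O(1)$ for $|k|\le R$.

\emph{Step 1: choice of the window.} Apply Proposition \ref{p:clt} with $\mathcal J=\emptyset$, $\psi_2=1$ and $\psi_1(t)=(|t|-r)_+$. With \eqref{e:short}, this gives for each fixed $c_1>0$
\begin{equation}\label{e:tail}
\bP(|h(x)|\ge t)+\bP(|h_T(x)|\ge t)\le C(\log N)^{-c}K/t,\qquad t\ge c_1K.
\end{equation}
By \eqref{e:hl} the same tail bound holds for $\zeta_k$, $|k|\le R$. By Theorem \ref{t:rig}, values of $\zeta_k$ above $C(\log N)^2$ are negligible. So $\zeta_k^+=(\zeta_k-K/4)_+$ has mean at most $CK(\log N)^{-c}$.

We claim that there is a deterministic $L\in[L_0,2L_0]$ for which the following is likely in both ensembles:
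\begin{equation}\label{e:avg}
\frac1m\sum_{j=L+1}^{L+m}\zeta_{\pm j}\le\frac{3K}8\qquad\text{for all }1\le m\le L_1.
\end{equation}
It suffices to bound the averages of $\zeta^+$ by $K/8$. By the Hardy--Littlewood maximal inequality, the number of $L$ for which this fails with some $m\le L_0$ is at most $CK^{-1}\sum_{|j|\le3L_0}\zeta_j^+$. Take expectations, add the two ensembles, and choose the best $L$. The averages with $m>L_0$ are bounded by constant multiples of $O(\log\log N)$ dyadic averages $2^{-p}\sum_{|j|\le2^p}\zeta_j^+$. Markov's inequality handles these.

\emph{Step 2: removing the potential.} Let $\cF$ be generated by the $y_j$ with $|j|>L$, and let $\mathbf y=(y_j)_{L<|j|\le R}$. We consider only exterior data that satisfy \eqref{e:avg} and come from a configuration with $\|h\|_\infty\le C(\log N)^2$. On admissible $(y_k)_{|k|\le L}$ define
\[
\nu_{\mathbf y}\ \propto\prod_{-L\le j<k\le L}W(y_k-y_j)\prod_{|k|\le L<|j|\le R}W(|y_k-y_j|).
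\]
The conditional law given $\cF$ has an additional one-body factor. For $|y|\le CL$, its logarithmic increment at $y$ is
\[
-V'(x_0/N)-\sum_{|j|>R}\frac\beta{y_j}+O(L/R)=O\Big(\frac{L+(\log N)^2}R+\frac RN\Big)=O(N^{-2/5}).
\]
Here we replaced the sum by an integral and used $\beta\Re G=V'$ in the band. There are $O(L)$ particles in a range of length $O(L)$. So the conditional law equals $\nu_{\mathbf y}$ up to a factor $1+O(N^{-1/5})$. The same holds for the second ensemble and $\nu_{\tilde{\mathbf y}}$.

\emph{Step 3: ordering.} For $t\in\bZ$, the law $\nu_{\mathbf y+t}$ is the translate of $\nu_{\mathbf y}$ by $t$. Since $\omega$ decreases, Lemma \ref{l:mono} gives $\nu_{\mathbf y-1}\preceq\nu_{\mathbf y}$. We claim that also
\begin{equation}\label{e:order}
\nu_{\mathbf y-K}\preceq\nu_{\tilde{\mathbf y}}\preceq\nu_{\mathbf y+K}.
\end{equation}
The boundary data need not be ordered coordinatewise; only the averages \eqref{e:avg} will matter.

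By symmetry it suffices to prove the second relation. Consider the one-body factors produced by the right boundary. Their supports are ordered, by \eqref{e:avg} with $m=1$. Take $|y|\le CL$ with $y\le\tilde y_{L+1}-\theta$, and put $s_j=y_j+K-y$ and $t_j=\tilde y_j-y$. We need $\sum_{L<j\le R}(\omega(t_j)-\omega(s_j))\ge0$. By convexity, this sum is at least
\[
\sum_{L<j\le R}|\omega'(s_j)|\,(K-\zeta_j-\tilde\zeta_j).
\]
The coefficients $|\omega'(s_j)|$ decrease in $j$. By Abel summation and \eqref{e:avg}, the terms with $j\le L+L_1$ contribute at least $\frac K4\sum_{L<j\le2L}|\omega'(s_j)|\ge cK/L$. The remaining terms contribute at least $-C(\log N)^2/L_1$. So the sum is positive. For the left boundary use $s_j=y-\tilde y_{-j}$ and $t_j=y-y_{-j}-K$. Lemma \ref{l:mono} now gives \eqref{e:order}.

Let $p$ and $\tilde p$ be the laws of $(\lambda_0,\dots,\lambda_n)$ under $\nu_{\mathbf y}$ and $\nu_{\tilde{\mathbf y}}$. They satisfy hypothesis (a) of Lemma \ref{l:pattern}. They have the required positivity, because $\lambda_{L+1}\ge cL$ and $\lambda_{-L-1}\le-cL$.

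\emph{Step 4: hypothesis (b).} Apply Proposition \ref{p:clt} with this $\cF$, with $T=N^{1/30}$ and with $x=x_0+4K$. By \eqref{e:hl}, $h(x)\le-C_1K$ implies $\lambda_0\ge4K$, where $C_1$ does not depend on $\ve$. Choose $\psi_1,\psi_2$ with values in $[0,1]$ as follows. Let $\psi_1$ vanish to the right of $-(C_1+3)K/\sigma$ and equal one to the left of $-(C_1+3)K/\sigma-1$. Let $\psi_2$ equal one on $[-K/\sigma,K/\sigma]$ and vanish outside twice this interval. Fix $\ve$ so small that $\bE\psi_1(\mathcal N)\ge(\log N)^{-1/10}$.

By \eqref{e:tail}, it is likely that $\bE[\psi_2(Z)|\cF]\ge1/2$. It is also likely that the error in Proposition \ref{p:clt} is at most $(\log N)^{-1/4}$. By \eqref{e:short}, the same is true of $\bP(|h(x)-h_{T_0}(x)|>K\,|\,\cF)$. On these events,
\[
\bP(\lambda_0\ge4K\,|\,\cF)\ge\tfrac12(\log N)^{-1/10}-2(\log N)^{-1/4}.
\]
The event $\lambda_n\le-4K$ is treated in the same way. By Step 2, (b) is likely to hold with $\kappa=\log\log N/K$.

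\emph{Step 5: hypothesis (c).} Let $M=\lceil(\log N)^{1/4}\rceil$. By Step 1, $|\lambda_0|\le K$ is likely. If in addition $\lambda_n-\lambda_0>M$, then $U$ misses an interval of length $M/n$ within $O(K)$ of $x_0$. Let $x$ be the integer nearest to its midpoint, and let $\eta=c_2M$ with $c_2$ small. Then $|\Im\cG(x+\ri\eta)|\le Cc_2$, and so $|\Delta(x+\ri\eta)|\ge c$. By \eqref{e:locallaw} and a union bound, this has probability $O(KM^{-8})$. Markov's inequality shows that (c) is likely to hold in both ensembles, with error $C(\log N)^{-c}$.

Since $M\kappa\le(\log N)^{-1/5}$, Lemma \ref{l:pattern} shows that the conditional gap laws are within $C(\log N)^{-c}$ for a likely set of pairs of exterior data. Averaging completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bulk}]
Fix a regular sequence and $E\in(A,B)$. Let $Q_N(E)$ be the law of the $n$ gaps following the particle whose classical location is nearest to $E$. Apply Proposition \ref{p:bulk} along $N,N^2,N^4,\dots$. The errors form a geometric series, so
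\[
d_{\rm TV}(Q_N(E),Q_{\tilde N}(E))\le C(\log N)^{-c}\qquad\text{for all }\tilde N\ge N,
\]
locally uniformly in $E$. Thus $Q_N(E)$ converges at this rate to a probability measure $Q(E)$.

The proposition, applied to two sequences, shows that $Q(E)$ depends only on $\theta$ and $\rho(E)$. Applied to two nearby points with $N=\lfloor|E-\tilde E|^{-1}\rfloor$, it gives continuity. Applied with $\tilde\imath=i+1$, it gives stationarity. Every density $\varrho\in(0,\theta^{-1})$ occurs in the example of Section \ref{s:jack}, where $\rho$ is strictly monotone in the band. Kolmogorov's extension theorem now defines $\mathsf S_{\theta,\varrho}$. Taking $E=\gamma_i$ gives the stated bound.
\end{proof}

\section{Examples}

\subsection{Analytic Weights}

In our coordinates, Assumptions 1.2, 1.3 and 1.5 of \cite{GH} read as follows.
\begin{enumerate}
\item[(1)] We have $a=N\hat a+O(\log N)$, $b=N\hat b+O(\log N)$ and $\log w(y)=-NV(y/N)+O(\log N)$. The function $V$ is $C^2$ on $(\hat a,\hat b)$, and $V'$ has at most logarithmic singularities at the ends.
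\item[(2)] We have $w(y)/w(y-1)=\psi^+_N(y)/\psi^-_N(y)$, where $\psi_N^\pm(Nz)=\phi^\pm(z)+O(1/N)$ are holomorphic near $[\hat a,\hat b]$. The vanishing of the weight just outside the allowed sites is expressed by $\psi_N^-(a+\theta)=\psi_N^+(b+1)=0$.
\item[(3)] Let $\rho$ be the constrained equilibrium density, and put $\Psi^\pm=\phi^\pm e^{\pm\theta G}$. For some $\hat a<A<B<\hat b$, the function $(\Psi^--\Psi^+)/\Sigma$ is holomorphic and nonzero near $[\hat a,\hat b]$.
\end{enumerate}
We use two results of \cite{BGG}, recalled in \cite[Section 1.1 and Proposition 2.3]{GH}. First, under (1) and (2), $\phi^+/\phi^-=e^{-V'}$, and $\Psi^++\Psi^-$ is holomorphic near $[\hat a,\hat b]$. Second, let $\mathcal D^2$ be the logarithmic energy of the difference between $\rho$ and the empirical measure of the $\ell_i/N$, smoothed at scale $N^{-3}$. Under (1),
\[
\bP(\mathcal D\ge t)\le\exp\big(CN(\log N)^2-ct^2N^2\big).
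\]
Take $t=N^{-1/3}$, and test against trapezoids with ramps of width $N^{-1/2}$. Their $H^{1/2}$ seminorms are $O(\sqrt{\log N})$, so
\begin{equation}\label{e:LLN}
\|h\|_\infty\le N^{3/4}\quad\text{w.o.p.}
\end{equation}

\begin{proposition}\label{p:GH}
Conditions (1)--(3) imply regularity.
\end{proposition}

\begin{proof}
A zero of $\phi^+$ or $\phi^-$ in $[A,B]$ would be a zero of both, contradicting (3). So $v_N(z)=-\log(\psi_N^+/\psi_N^-)(Nz+1)$ is holomorphic near $[A,B]$. Since $\Psi^\pm=\phi^+e^{V'/2}e^{\pm u}$, property (ii) follows.

The functions $\Psi^\pm$ are holomorphic near $[\hat a,A)$. Hence $e^{\theta G}$ continues across $(\hat a,A)$, and this interval is void or saturated, as noted in \cite[Section 1.1]{GH}. On it, $\Psi^+/\Psi^-=e^{2u}>0$. By (3), $|\Psi^+|-|\Psi^-|$ is therefore bounded away from zero on $[\hat a,A-\ve/2]$. By \eqref{e:sqrt}, it is positive in the void case and negative in the saturated case.

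In the void case, uniformly for $y\le N(A-\ve/2)$,
\[
\frac{w(y+1)}{w(y)}e^{\beta G(y/N)}=\frac{|\Psi^+(y/N)|+o(1)}{|\Psi^-(y/N)|+o(1)}\ge e^\kappa
\]
for a constant $\kappa>0$. By \eqref{e:LLN} and Lemma \ref{l:out}, with $m=N^{3/4}$ and $T=\ve N$, we get (iii) on this side.

In the saturated case $e^{\theta G}$ has a simple zero at $\hat a$. So $\Psi^+(\hat a)=0\ne\Psi^-(\hat a)$, and $\phi^-$ has a simple zero at $\hat a$. Now $\psi_N^-(a+\theta)=0$ forces $a=N\hat a+O(1)$, which is (i). It also shows that $N\psi_N^-(y+1)/(y+1-\theta-a)$ converges uniformly to $\phi^-(z)/(z-\hat a)$, where $z=y/N$. By \eqref{e:dualw} and \eqref{e:dualG},
\[
\frac{w^*(x+1)}{w^*(x)}e^{2\theta^*G^*(x/N)}=\frac{|\Psi^-(z)|+o(1)}{|\Psi^+(z)|+o(1)}\ge e^\kappa.
\]
Apply Lemma \ref{l:out} to the dual ensemble. The right side is treated by reflection.
\end{proof}

\subsection{Jack Deformation of the Plancherel Measure}\label{s:jack}

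We use the following computations from \cite[Section 6.4]{GH}, valid for all $\theta>0$. Fix a large constant $\mathfrak c$, and let the size of the partition be Poisson with mean $M=N^2/\mathfrak c^2$. With probability $1-e^{-cN}$, the diagram fits in an $N\times N$ square. Conditionally on this, the points $\ell_i=\lambda_{N+1-i}+(i-1)\theta$ have law \eqref{e:model} with
\[
a=-\theta,\qquad b=a+N(1+\theta),\qquad w(y)=\frac{(\theta M)^y}{\Gamma(y+1)\Gamma(y+\theta)}.
\]
Condition (1) holds, and so does \eqref{e:LLN}. The band has endpoints $A,B=\theta\mp2\sqrt\theta/\mathfrak c$, with saturation on the left and a void on the right. In the band,
\[
\rho(x)=\frac2{\pi\theta}\arctan\sqrt{\frac{B-x}{x-A}},\qquad\text{and}\qquad e^{u(z)}=\frac{\mathfrak c}{2\sqrt\theta}\big(z-\theta-\Sigma(z)\big).
\]

Thus $\cosh u=\mathfrak c(z-\theta)/(2\sqrt\theta)$ and $H=-\mathfrak c/(2\sqrt\theta)$, so (i) and (ii) hold. Moreover $e^{2u}<1$ on $\bR\setminus[A,B]$. On the right, $e^{\beta G(y/N)}w(y+1)/w(y)$ converges uniformly to $e^{2u}$. On the left, \eqref{e:dualw} simplifies to $(b-y)(b-y-1+\theta)/(\theta M)$, so the corresponding dual quantity converges uniformly to $e^{-2u}$. Lemma \ref{l:out}, applied to the reflected ensemble and to the dual ensemble, gives (iii). The sequence is therefore regular. In particular, Theorem \ref{t:bulk} gives the local limit of the Poissonized Jack--Plancherel measure in the bulk.

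\begin{proof}[Proof of Corollary \ref{c:jack}]
At the right edge the square root coefficient is $s_B=\mathfrak c^{1/2}\theta^{-5/4}$. By \cite{RRV}, the points $N^{2/3}(x^G_{N+1-k}-2)$, $k\le m$, converge jointly to the largest points of Airy$_\beta$. Theorem \ref{t:edge} therefore gives the claim for the Poissonized measure, with $M$ in place of $n$.

We remove the Poissonization in the usual way \cite{Jo,GH}. Kerov's growth process \cite{Ke} couples the Jack--Plancherel measures so that the diagram increases with its size. Choose $M_\pm=n\pm n^{3/5}+O(\sqrt n)$ of the form $N^2/\mathfrak c^2$. With probability tending to one, the diagram of size $n$ lies between the two Poissonized diagrams. The centerings differ by $O(n^{1/10})=o(n^{1/6})$, and the result follows.
\end{proof}

\end{document}
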